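# Subquadratic Hurwitz identities over the rationals, and an exponential gap in zero-error capacity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the product of two sums of $n$ squares is a sum of $O(n^{1.997})$ squares of bilinear forms with rational coefficients. Over the real numbers the best previous bound was $O(n^2/\log n)$, from the Hurwitz–Radon identities. The same construction shows that the entanglement-assisted zero-error capacity of a classical channel can be exponentially larger than its unassisted zero-error capacity. This answers a question of Leung, Mančinska, Matthews, Ozols and Roy.

## 1. Introduction

### The Hurwitz problem

For a commutative ring $K$, let $N_K(r,s)$ be the least $N$ for which there is an identity
$$(\xi_1^2+\dots+\xi_r^2)(\eta_1^2+\dots+\eta_s^2)=z_1^2+\dots+z_N^2,$$
where the $z_i$ are bilinear forms in $\xi,\eta$ with coefficients in $K$. Hurwitz [8] asked in 1898 for the possible sizes of such identities; see [14] for the history. Over $\mathbb R$, one is asking for bilinear maps $f:\mathbb R^r\times\mathbb R^s\to\mathbb R^N$ with $|f(\xi,\eta)|=|\xi||\eta|$. Trivially $N_K(r,s)\le rs$.

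The main previous results are the following.

- Hurwitz [8] and Radon [13] showed that $N_{\mathbb R}(r,s)=s$ exactly when $r\le\rho(s)$, where $\rho(2^k)=2k+O(1)$. Cutting the variables into blocks gives $N_{\mathbb R}(n,n)=O(n^2/\log n)$, with integer coefficients.
- Morier-Genoud and Ovsienko [11] obtained explicit Hurwitz–Radon identities from twisted group algebras of $(\mathbb Z_2)^n$. Their method produced new infinite families [7, 9], which do not improve this order of growth.
- Hrubeš [5] proved $N_K(n,n)=O(n^{1.62})$ for $K=\mathbb C$ and for fields of positive characteristic.
- Zhang and Zhu [15] showed that the real and complex problems differ: $N_{\mathbb C}(12,12)<N_{\mathbb R}(12,12)$.
- The known lower bounds over $\mathbb R$ are linear. Over $\mathbb Z$, Hrubeš, Wigderson and Yehudayoff [6] proved $\Omega(n^{6/5})$.

A complex identity needs only a Gram matrix of low rank. A real identity needs one that is also positive semidefinite, and Hrubeš's construction does not provide this. To my knowledge, $O(n^2/\log n)$ has remained the best bound over $\mathbb R$. We improve it by a power of $n$.

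**Theorem 1.** *For all positive integers $r\le s$,*
$$N_{\mathbb R}(r,s)\le N_{\mathbb Q}(r,s)\le 2^{13}\,r^{0.997}s.$$
*In particular, $N_{\mathbb Q}(n,n)=O(n^{1.997})$.*

Together with [5], this gives a polynomial saving over every field. The saving is larger when $s$ is a large fixed power of $r$.

**Theorem 2.** *For every $\varepsilon>0$ there is a constant $C$ such that $N_{\mathbb Q}(r,s)\le C\,r^{3/4+\varepsilon}s$ whenever $s\ge r^C$.*

For comparison, Hurwitz–Radon blocks save a factor $r^c$ over the trivial bound only when $s$ is exponential in $r^c$.

### Zero-error capacity

Let $C_0(\mathcal G)$ be the zero-error capacity, in bits, of a channel with confusability graph $\mathcal G$. Let $C_0^E(\mathcal G)$ be the same capacity when sender and receiver share entanglement.

Leung, Mančinska, Matthews, Ozols and Roy [10] found the first graphs with $C_0^E>C_0$. Their best example gives $C_0^E/C_0\ge\log 15/\log 9\approx1.23$, and they asked whether this ratio can be arbitrarily large. Further examples, also with bounded ratio, appear in [1, 2].

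The symplectic graph $\mathrm{sp}(2m)$ has the nonzero vectors of $\mathbb F_2^{2m}$ as vertices. Distinct vertices are adjacent when they are orthogonal for a fixed symplectic form. Peeters [12] proved that $C_0(\mathrm{sp}(2m))=\log_2(2m+1)$; a proof is also given in [10].

**Theorem 3.** *For all $m\ge1$,*
$$C_0^E(\mathrm{sp}(2m))\ge \frac m{2046}-4.$$
*Hence $C_0^E/C_0$ is unbounded, and $C_0^E$ can be exponential in $C_0$.*

Trivially $C_0^E(\mathrm{sp}(2m))\le 2m$, so Theorem 3 determines the order of growth of this capacity.

### Method

An elliptic quadric gives two sparse nonnegative functions related by an exact Fourier identity (§2). We turn this into an identity between positive semidefinite matrices, using a linear map that carries the Fourier transform to partial transposition (§3). Such maps can be tensored, so one example of constant size suffices. We build that example from operators whose commutation factors are Gauss sums (§4).

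The use of twisted commutation relations follows [8, 11, 13]. Combining them with a low-rank Gram matrix is an idea of Hrubeš [5]. The quadric and the Gauss sums are what provide positivity here.

The numerical constants are not optimized. The construction uses denominators, so it leaves open whether a polynomial saving is possible over $\mathbb Z$.

## 2. A Fourier identity

Let $R$ be a finite $\mathbb F_2$-vector space with a nondegenerate symmetric bilinear form $x\cdot y$. Put
$$\hat f(y)=|R|^{-1/2}\sum_{x\in R}(-1)^{x\cdot y}f(x).$$
Write $\delta$ for the indicator function of $\{0\}$. On any finite field of characteristic $2$, write $\psi(t)=(-1)^{\operatorname{Tr}t}$, where $\operatorname{Tr}$ is the trace to $\mathbb F_2$.

**Lemma 4.** *Suppose $|R|=Q^4$, where $Q\ge2$ is a power of $2$. For every function $w:R\to[0,\infty)$ there are sets $A,B\subset R\setminus\{0\}$ such that*
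$$\widehat{1_A}+1_B=(Q-1)(\delta+\hat\delta)\tag{1}$$
*and*
$$\sum_{x\in A}w(x)+\sum_{x\in B}w(x)\le\frac2Q\sum_{x\in R}w(x).\tag{2}$$

Identity (1) is the classical two-weight property of the elliptic quadric [3]. We include the computation.

*Proof.* On the four-dimensional $\mathbb F_Q$-space $L=\mathbb F_Q^2\oplus\mathbb F_{Q^2}$, consider the quadratic form
$$\Phi(x_1,x_2,z)=x_1x_2+z^{Q+1}.$$
Its polar form $\beta(x,y)=\Phi(x+y)+\Phi(x)+\Phi(y)$ is nondegenerate. The norm $z^{Q+1}$ takes each nonzero value of $\mathbb F_Q$ exactly $Q+1$ times. So, for $\lambda\in\mathbb F_Q^\times$,
$$\sum_{x\in L}\psi(\lambda\Phi(x))=Q\,\bigl(1-(Q+1)\bigr)=-Q^2.$$
Since $\lambda\Phi(x)+\beta(x,y)=\lambda\Phi(x+y/\lambda)+\Phi(y)/\lambda$, it follows that
$$\sum_{x\in L}\psi\bigl(\lambda\Phi(x)+\beta(x,y)\bigr)=-Q^2\,\psi(\Phi(y)/\lambda).$$
For $\lambda=0$ the left side equals $Q^4\delta(y)$. Averaging over $\lambda\in\mathbb F_Q$ gives
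$$\sum_{\Phi(x)=0}\psi(\beta(x,y))=Q^3\delta(y)-Q^2\,1_{\Phi(y)=0}+Q.$$
Let $Z=\{x\ne0:\Phi(x)=0\}$. Removing the term $x=0$, we get
$$\sum_{x\in Z}\psi(\beta(x,y))+Q^2\,1_Z(y)=(Q-1)\bigl(Q^2\delta(y)+1\bigr).\tag{3}$$
At $y=0$ this says $|Z|=(Q-1)(Q^2+1)$.

Choose an $\mathbb F_2$-linear isomorphism $g:L\to R$ uniformly at random. Let $g':L\to R$ be the isomorphism determined by $gx\cdot g'y=\operatorname{Tr}\beta(x,y)$. It is also uniformly distributed.

Put $A=gZ$ and $B=g'Z$. Since $\hat\delta$ is the constant $Q^{-2}$, dividing (3) by $Q^2$ gives (1) for every $g$. Each nonzero element of $R$ lies in $A$ with probability $|Z|/(Q^4-1)=1/(Q+1)$, and likewise for $B$. Hence (2) holds for some $g$. ∎

## 3. Fourier systems

Regard a matrix $X$ on $\mathbb C^r\otimes\mathbb C^s$ as an $r\times r$ array of $s\times s$ blocks $X_{ab}$. Its *partial transpose* $X^\Gamma$ is defined by
$$(X^\Gamma)_{ab}=X_{ba}.$$
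The ordinary transpose is written $X^t$ and the adjoint $X^*$.

Fix a cyclotomic field $K\subset\mathbb C$. Call a matrix *$K$-positive* if it is a sum of matrices $c\,T^*T$, with $c$ a positive rational and $T$ a matrix over $K$. Such matrices are positive semidefinite. The class is closed under sums, tensor products and transposition. It is also closed under $\operatorname{Gal}(K/\mathbb Q)$, since this group commutes with complex conjugation.

**Definition.** A *Fourier system over $K$, on $R$, of format $(r,s)$* consists of $K$-positive matrices $E_x,F_x$ $(x\in R)$ on $\mathbb C^r\otimes\mathbb C^s$ such that
$$E_0=F_0=I,\qquad E_x^\Gamma=|R|^{-1/2}\sum_{y\in R}(-1)^{x\cdot y}F_y\quad(x\in R).\tag{4}$$
Its *weight* is $\sum_{x\in R}\max(\operatorname{rank}E_x,\operatorname{rank}F_x)$.

**Lemma 5.**

(a) *Systems on $R,R'$, of formats $(r,s),(r',s')$ and weights $w,w'$, give a system on the orthogonal sum $R\oplus R'$, of format $(rr',ss')$ and weight at most $ww'$.*

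(b) *A system of format $(r,s)$ gives a system of format $(s,r)$ on the same $R$, with the same weight.*

*Proof.* For (a), take $E_x\otimes E'_{x'}$ and $F_x\otimes F'_{x'}$, with the factors regrouped as $\mathbb C^{rr'}\otimes\mathbb C^{ss'}$. Partial transposition and the Fourier transform both respect tensor products.

For (b), note that $(E_x^\Gamma)^t$ is the partial transpose of $E_x$ in the second factor. Transposing (4) therefore shows that $E_x,F_x^t$ form a system once the two tensor factors are exchanged. ∎

**Proposition 6.** *Suppose $|R|=Q^4$, where $Q\ge2$ is a power of $2$. If there is a Fourier system over $K$, on $R$, of format $(r,s)$ and weight $w$, then*
$$N_{\mathbb Q}(r,s)\le 8\,[K:\mathbb Q]\,w/Q.$$

*Proof.* For any sets $A,B$ satisfying (1), put
$$G=\frac1{2(Q-1)}\sum_{x\in A}E_x,\qquad H=\frac1{2(Q-1)}\sum_{y\in B}F_y.\tag{5}$$
By (4), every function $f$ satisfies $\sum_xf(x)E_x^\Gamma=\sum_y\hat f(y)F_y$. Hence
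$$G^\Gamma+H=\frac12\sum_y\bigl(\delta(y)+\hat\delta(y)\bigr)F_y=\frac12\bigl(F_0+E_0^\Gamma\bigr)=I.\tag{6}$$
By Lemma 4 we may choose $A,B$ so that $\operatorname{rank}(G+H)\le2w/Q$.

Let $v=\xi\otimes\eta$ with $\xi\in\mathbb Q^r$ and $\eta\in\mathbb Q^s$. For every matrix $X$,
$$v^tXv=\sum_{a,b}\xi_a\xi_b\,\eta^tX_{ab}\eta=v^tX^\Gamma v.$$
So (6) gives $v^t(G+H)v=|\xi|^2|\eta|^2$.

Let $S$ be the average of the Galois conjugates of $G+H$. It is rational, symmetric and positive semidefinite, and its rank is at most $2[K:\mathbb Q]w/Q$. It still satisfies $v^tSv=|\xi|^2|\eta|^2$.

Diagonalizing $S$ over $\mathbb Q$ gives
$$|\xi|^2|\eta|^2=\sum_{i=1}^{\operatorname{rank}S}c_i\,\ell_i(\xi\otimes\eta)^2,$$
with positive rationals $c_i$ and rational linear forms $\ell_i$. By Lagrange's theorem, each $c_i$ is a sum of four rational squares. ∎

Under tensor powers, this proposition gives a polynomial saving as soon as we have one system of weight less than $|R|^{1/4}rs$. We now construct systems of weight at most $3rs$ with $|R|$ arbitrarily large.

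## 4. A Fourier system from Gauss sums

The first step realizes arbitrary commutation phases. It is a variant of the Jordan–Wigner construction of Clifford modules.

**Lemma 7.** *For distinct $a,b\in\{1,\dots,d\}$, let $\zeta_{ab}\in K$ satisfy $|\zeta_{ab}|=1$ and $\zeta_{ba}=\overline{\zeta_{ab}}$. Put $W=(\mathbb C^2)^{\otimes d}$. There are isometries $\gamma_a,\gamma'_a:W\to W\oplus W$, with matrices over $K$, such that*
$$\gamma_b^*\gamma_a=\zeta_{ab}\,(\gamma'_a)^*\gamma'_b\qquad(a\ne b).\tag{7}$$
*Moreover, if $J$ exchanges the two summands of $W\oplus W$, then each of these isometries $\gamma$ satisfies*
$$\gamma\gamma^*+J\gamma\gamma^*J=I.\tag{8}$$

*Proof.* Let
$$\sigma=\begin{pmatrix}0&0\\1&0\end{pmatrix},\qquad D(z)=\begin{pmatrix}1&0\\0&z\end{pmatrix},\qquad \Omega=\begin{pmatrix}0&1\\1&0\end{pmatrix}^{\otimes d},$$
so that $D(z)\sigma=z\,\sigma D(z)$. Define
$$c_b=D(\zeta_{b1})\otimes\dots\otimes D(\zeta_{b,b-1})\otimes\sigma\otimes I\otimes\dots\otimes I,\qquad \tilde c_b=\Omega c_b\Omega.$$

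For $a<b$, the tensor factors of $c_b^*$ and $c_a$ commute in every position except position $a$. There they are $D(\zeta_{ab})$ and $\sigma$. Thus
$$c_b^*c_a=\zeta_{ab}\,c_ac_b^*.$$
Taking adjoints gives the same relation for $a>b$. Conjugating by $\Omega$ gives it for the operators $\tilde c_a$. So (7) holds for
$$\gamma_av=(c_av,\ \tilde c_av),\qquad \gamma'_av=(c_a^*v,\ \tilde c_a^*v).$$

Let $n_a$ be the projection $\operatorname{diag}(0,1)$ acting in position $a$. Directly from the definitions,
$$c_ac_a^*=\tilde c_a^*\tilde c_a=n_a,\qquad c_a^*c_a=\tilde c_a\tilde c_a^*=I-n_a,\qquad c_a\tilde c_a^*=c_a^*\tilde c_a=0.$$
Hence $\gamma_a$ and $\gamma'_a$ are isometries, and
$$\gamma_a\gamma_a^*=n_a\oplus(I-n_a),\qquad \gamma'_a(\gamma'_a)^*=(I-n_a)\oplus n_a.$$
This proves (8). ∎

**Proposition 8.** *Let $q\ge4$ be a power of $4$, let $d=q-1$, and let $K=\mathbb Q(e^{2\pi i/d})$. Give $\mathbb F_q$ the form $x\cdot y=\operatorname{Tr}(xy)$. There is a Fourier system over $K$, on $\mathbb F_q$, of format $(d,2^d)$ and weight at most $3d\,2^d$.*

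*Proof.* For a nontrivial character $\chi$ of $\mathbb F_q^\times$, let $g(\chi)=\sum_{y\ne0}\chi(y)\psi(y)$ be its Gauss sum. We use the standard facts that $|g(\chi)|=\sqrt q$ and
$$\sum_{y\ne0}\chi(y)\psi(xy)=\begin{cases}\bar\chi(x)\,g(\chi),&x\ne0,\\0,&x=0.\end{cases}\tag{9}$$
Since $\psi$ is real, we also have $g(\bar\chi)=\overline{g(\chi)}$.

Index the basis $e_a$ of $\mathbb C^d$ by the characters $a$ of $\mathbb F_q^\times$. Apply Lemma 7 with
$$\zeta_{ab}=g(\bar ab)/\sqrt q\qquad(a\ne b).$$
These numbers lie in $K$ because $\sqrt q$ is an integer.

For $x\ne0$, define $T_x,T'_x:\mathbb C^d\otimes W\to W\oplus W$ by
$$T_x(e_a\otimes v)=a(x)\,\gamma_av,\qquad T'_x(e_a\otimes v)=a(x)\,\gamma'_av.$$
Put $\mu=1/(\sqrt q+1)$, and set
$$E_0=F_0=I,\qquad E_x=\mu\,T_x^*T_x,\qquad F_x=\mu\,(T'_x)^*T'_x\quad(x\ne0).$$
These matrices are $K$-positive. For $x\neq0$ their ranks are at most $2\cdot2^d$. The weight is therefore at most $d2^d+d\cdot2\cdot2^d=3d2^d$.

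It remains to check (4), block by block.

*Off-diagonal blocks.* Let $a\ne b$ and $\chi=\bar ab$. The $(a,b)$ block of the right side of (4) is
$$\mu q^{-1/2}\sum_{y\ne0}\psi(xy)\chi(y)\,(\gamma'_a)^*\gamma'_b.$$
For $x=0$ it vanishes, as required. For $x\ne0$, by (9) and (7), it equals
$$\mu\,\bar\chi(x)\,\zeta_{ab}\,(\gamma'_a)^*\gamma'_b=\mu\,\overline{b(x)}\,a(x)\,\gamma_b^*\gamma_a=(E_x)_{ba}.$$

*Diagonal blocks.* The $(a,a)$ block of the right side of (4) is the identity times
$$q^{-1/2}\Bigl(1+\mu\sum_{y\ne0}\psi(xy)\Bigr).$$
For $x=0$ this scalar is $q^{-1/2}(1+\mu(q-1))=1$. For $x\ne0$ it is $q^{-1/2}(1-\mu)=\mu$. In both cases the block equals $(E_x)_{aa}$. ∎

## 5. Proofs of Theorems 1 and 2

Setting variables to zero shows that $N_{\mathbb Q}$ is monotone. Cutting the variables into blocks gives
$$N_{\mathbb Q}(r,s)\le\lceil r/r'\rceil\,\lceil s/s'\rceil\,N_{\mathbb Q}(r',s').\tag{10}$$

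**Proof of Theorem 1.** Take $q=256$ in Proposition 8. Then $[K:\mathbb Q]=\varphi(255)=128$. Put $n_0=255\cdot2^{255}<2^{263}$.

For $h\ge1$, use Lemma 5 to tensor $h$ copies of this system with $h$ copies of the system of reversed format. The result has format $(n,n)$ with $n=n_0^h$, and weight at most $(3n_0)^{2h}=9^hn^2$. It is a system on a space of size $256^{2h}=Q^4$, where $Q=16^h$.

Since $n_0^{0.003}<2^{0.8}<16/9$, Proposition 6 gives
$$N_{\mathbb Q}(n,n)\le2^{10}\,(9/16)^h\,n^2\le2^{10}\,n^{1.997}.$$
This bound also holds, trivially, for $h=0$.

Given $r\le s$, choose $n=n_0^h$ with $n\le r<n_0n$. By (10),
$$N_{\mathbb Q}(r,s)\le\frac{4rs}{n^2}\cdot2^{10}n^{1.997}=2^{12}\,(r/n)^{0.003}\,r^{0.997}s\le2^{13}\,r^{0.997}s.\qquad∎$$

**Proof of Theorem 2.** We may assume $\varepsilon\le1/4$ and $r\ge2$. Choose a power $q$ of $4$ such that $d=q-1$ satisfies $d^\varepsilon\ge3$. Let $k$ be the least even integer with $d^k\ge r$. Then $d^k<d^2r$ and $k\le3\log_2r$. Put $s_0=2^{dk}$, so that $s_0\le r^{3d}$.

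Apply Proposition 6 to the $k$th tensor power of the system in Proposition 8. Here $Q=q^{k/4}$ is a power of $2$, and we obtain
$$N_{\mathbb Q}(r,s_0)\le 8d\,\bigl(3d\,q^{-1/4}\bigr)^k s_0\le 8d\,(d^k)^{3/4+\varepsilon}s_0\le8d^3\,r^{3/4+\varepsilon}s_0.$$
By (10), $N_{\mathbb Q}(r,s)\le16d^3r^{3/4+\varepsilon}s$ for all $s\ge s_0$. Take $C=16d^3$. ∎

## 6. Proof of Theorem 3

Write $u\simeq v$ when two vertices of a graph are equal or adjacent. In the strong product $\mathcal G\boxtimes\mathcal H$, the relation $\simeq$ holds exactly when it holds in both coordinates.

We use the standard description of entanglement-assisted codes from [4] (see also [2]). An *$M$-message code* for $\mathcal G$ is a family of positive semidefinite matrices $\rho_i^u$, indexed by $1\le i\le M$ and the vertices $u$, such that:

- $\sum_u\rho_i^u$ is nonzero and independent of $i$;
- $\rho_i^u\rho_j^v=0$ whenever $i\ne j$ and $u\simeq v$.

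Let $\alpha^*(\mathcal G)$ be the largest such $M$. Then
$$C_0^E(\mathcal G)=\lim_{n\to\infty}\frac1n\log_2\alpha^*(\mathcal G^{\boxtimes n}).$$
A code for an induced subgraph extends by zero. So $C_0^E$ does not increase on passing to an induced subgraph.

The next lemma converts suitable real Hurwitz identities into codes. The underlying protocol uses remote state preparation, with the side information sent through further uses of the channel. This idea is adapted from [2].

**Lemma 9.** *Let $m\ge1$, let $U$ be a Euclidean space, and let $L_1,\dots,L_r:\mathbb R^{2^m}\to U$ be linear maps with*
$$L_a^tL_b+L_b^tL_a=2\delta_{ab}I.$$
*Suppose there are orthogonal operators $O_1,\dots,O_\kappa$ on $U$ such that $\sum_jO_jL_aL_a^tO_j^t$ is independent of $a$. Then*
$$C_0^E(\mathrm{sp}(2m+2))\ge\log_2\frac r{2\kappa}.$$

*Proof.* For $v=(x,y)\in\mathbb F_2^m\times\mathbb F_2^m$, put $\theta(v)=\sum_ix_iy_i$. Let $\mathcal G$ be the graph on $\mathbb F_2^{2m}$ in which $v\simeq v'$ exactly when $\theta(v+v')=0$.

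The polar form of $\theta$ is symplectic. After adding a hyperbolic plane, the symplectic product of $(v,1,\theta(v))$ and $(v',1,\theta(v'))$ is $\theta(v+v')$. So $\mathcal G$ is an induced subgraph of $\mathrm{sp}(2m+2)$, and it suffices to bound $C_0^E(\mathcal G)$.

Consider the real Pauli matrices
$$P_v=\bigotimes_{i=1}^m\begin{pmatrix}0&1\\1&0\end{pmatrix}^{x_i}\begin{pmatrix}1&0\\0&-1\end{pmatrix}^{y_i}.$$
They form an orthogonal basis of the real $2^m\times2^m$ matrices for $\langle X,Y\rangle=\operatorname{tr}X^tY$, each with squared norm $2^m$. They satisfy $P_{v'}P_v^t=\pm P_{v+v'}$ and $P_v^t=(-1)^{\theta(v)}P_v$.

On $\operatorname{Hom}(\mathbb R^{2^m},U)$, define positive semidefinite operators of rank one by
$$\pi_a^{j,v}(Y)=\langle O_jL_aP_v,\,Y\rangle\;O_jL_aP_v.$$
They have two properties.

(i) *The sum $\sum_{j,v}\pi_a^{j,v}$ is nonzero and independent of $a$.* Indeed, expanding in the Pauli basis gives $\sum_v\pi_a^{j,v}(Y)=2^mO_jL_aL_a^tO_j^tY$.

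(ii) *If $a\ne b$ and $v\simeq v'$, then $\pi_a^{j,v}\pi_b^{j,v'}=0$.* Indeed,
$$\langle O_jL_aP_v,\,O_jL_bP_{v'}\rangle=\operatorname{tr}\bigl(L_a^tL_b\,P_{v'}P_v^t\bigr)=0,$$
because $L_a^tL_b$ is skew-symmetric and $P_{v'}P_v^t$ is symmetric.

Now take an $M$-message code for any graph $\mathcal H$, with $M\ge\kappa$. Label $\kappa\lfloor M/\kappa\rfloor$ of its messages by pairs $(i,j)$, where $1\le i\le\lfloor M/\kappa\rfloor$ and $1\le j\le\kappa$. Define
$$\tilde\rho_{(a,i)}^{(v,u)}=\sum_j\pi_a^{j,v}\otimes\rho_{(i,j)}^u.$$
We claim that this is a code for $\mathcal G\boxtimes\mathcal H$ with messages $(a,i)$.

The sum over $(v,u)$ is nonzero and independent of $(a,i)$, by (i). For orthogonality, suppose $(a,i)\ne(b,i')$, $v\simeq v'$ and $u\simeq u'$. The product of the two matrices is a sum of terms
$$\pi_a^{j,v}\pi_b^{j',v'}\otimes\rho_{(i,j)}^u\rho_{(i',j')}^{u'}.$$
The second factor vanishes unless $(i,j)=(i',j')$. In that case $a\ne b$, and the first factor vanishes by (ii). This proves the claim.

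Thus $M_n=\alpha^*(\mathcal G^{\boxtimes n})$ satisfies $M_{n+1}\ge r\lfloor M_n/\kappa\rfloor$. Since $\mathcal G$ is not complete, $M_n\ge2^n$. For all large $n$ we therefore have $M_n\ge\kappa$, and so $M_{n+1}\ge\frac r{2\kappa}M_n$. The lemma follows. ∎

**Proof of Theorem 3.** Take $q=1024$, $d=1023$ and $k=2h$ with $h\ge1$. Consider the $k$th tensor power of the system in Proposition 8. It is a system on $R=\mathbb F_q^k$, with $Q=2^{5h}$ and format $(r,2^{dk})$, where $r=d^k$. For a tuple $a$ of characters and $u\in(\mathbb F_q^\times)^k$, write $a(u),\gamma_a,\gamma'_a,T_u,T'_u$ for the products over the $k$ coordinates.

*The Hurwitz identity.* In one coordinate, orthogonality of characters gives
$$E_0=I=\frac1d\sum_{u\ne0}T_u^*T_u.$$
So if $x\in R$ has $z(x)$ zero coordinates, then $E_x$ is a positive combination of $d^{z(x)}$ of the matrices $T_u^*T_u$. The same holds for $F_x$, with $T'_u$ in place of $T_u$.

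Apply Lemma 4 with $w(x)=d^{z(x)}$, whose total is $(2d)^k$. The matrices in (5) then have the form
$$G=\sum_{u\in S}\lambda_u\,T_u^*T_u,\qquad H=\sum_{u\in S'}\lambda'_u\,(T'_u)^*T'_u,$$
with positive coefficients and
$$p:=|S|+|S'|\le 2(2d)^k/Q.$$

Let $U$ be the direct sum of $p$ copies of $(W\oplus W)^{\otimes k}$. Define $L_a:W^{\otimes k}\to U$ by its $p$ components
$$\sqrt{\lambda_u}\;a(u)\,\gamma_a\quad(u\in S),\qquad \sqrt{\lambda'_u}\;a(u)\,\gamma'_a\quad(u\in S').$$
Then $L_a^*L_b=(G+H)_{ab}$. Adding (6) to its partial transpose gives
$$L_a^*L_b+L_b^*L_a=2\delta_{ab}I.$$

*The operators $O_j$.* For $t\in\mathbb Z/p\mathbb Z$ and $\epsilon\in\{0,1\}^k$, let $O_{t,\epsilon}$ be the unitary operator that acts on the $\ell$th summand of $U$ as
$$e^{2\pi i t\ell/p}\,J^{\epsilon_1}\otimes\dots\otimes J^{\epsilon_k}.$$
Consider $\sum_{t,\epsilon}O_{t,\epsilon}L_aL_a^*O_{t,\epsilon}^*$. The sum over $t$ kills the blocks between different summands. By (8), the sum over $\epsilon$ then turns the diagonal blocks into $p\lambda_uI$ and $p\lambda'_uI$. The result is independent of $a$.

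*Conclusion.* Regard all these spaces as real Euclidean spaces. Adjoints become transposes, unitary operators become orthogonal, and $W^{\otimes k}$ has real dimension $2^{2046h+1}$. Lemma 9 applies with $\kappa=2^kp$, and
$$\frac r{2\kappa}\ge\frac{Q}{4\cdot4^k}=2^{h-2}.$$
Hence $C_0^E(\mathrm{sp}(2m))\ge h-2$ for $m=2046h+2$. The same bound holds for all larger $m$, because smaller symplectic graphs are induced subgraphs of larger ones.

For $m\ge2048$, take $h=\lfloor(m-2)/2046\rfloor$, which is at least $m/2046-2$. This gives the stated bound. For $m<2048$ the bound is negative and there is nothing to prove. ∎
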